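# Ergodicity of the universal family of hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of a compact hyperkähler manifold with $b_2\ge5$ acts ergodically on the universal family over Teichmüller space and on all its fibre powers. The associated flow on pointed Ricci-flat manifolds is mixing. For K3 surfaces we also determine all dense orbits in the universal family.

## Introduction

By a theorem of Verbitsky [Ve2], the mapping class group of a compact hyperkähler manifold with $b_2>3$ acts ergodically on Teichmüller space. For $b_2\ge5$, an orbit is dense exactly when the period plane $\operatorname{Re}H^{2,0}$ contains no non-zero rational vector [Ve3, Theorems 2.5 and 3.1]. The proofs use the global Torelli theorem to pass to a homogeneous space, where the theorems of Moore and Ratner apply.

Many invariants, however, depend on a manifold *and a point of it*. One is thus led to ask whether the action on the *universal family* is ergodic. As far as we know, this question is due to Verbitsky (see [Ve4] for the background), and it has been open even for K3 surfaces. The universal family is not homogeneous, and periods do not see the points of a fibre. The closest results concern a single fibre. Cantat [Ca] for K3 surfaces, and Amerik and Verbitsky [AV3] in general, showed that two parabolic automorphisms with distinct Lagrangian fibrations generate an ergodic group (see also [CD]). But the fibres with such automorphisms form a null set.

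The aim of this note is to answer the question affirmatively.

By a hyperkähler manifold we mean a simply connected compact Kähler manifold $X$, of dimension $2n$, whose $H^{2,0}$ is spanned by a symplectic form $\sigma$. We write $\mu$ for the probability measure proportional to $(\sigma\bar\sigma)^n$. Let $M$ be the underlying smooth manifold, $(\Lambda,q)$ its Beauville–Bogomolov lattice, and $b=b_2(M)$.

Fix a component $\mathrm{Teich}=\mathrm{Comp}/\mathrm{Diff}_0(M)$ of the Teichmüller space of such complex structures. Let $\mathrm{Mod}$ be its stabilizer in the mapping class group, and put
$$\mathrm{Univ}_k:=(\mathrm{Comp}\times M^k)/\mathrm{Diff}_0(M).$$
The $\mathrm{Mod}$-orbits in $\mathrm{Univ}_k$ are the isomorphism classes of pointed manifolds $(X,x_1,\dots,x_k)$. This space is covered by the $k$-th fibre powers of countably many Kuranishi families, and these define its measurable sets and null sets.

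We also need a probability space. Let $\mathfrak M$ be the corresponding component of the moduli space of marked manifolds. Let $G=SO^0(\Lambda_{\mathbf R})$, and let $\Gamma$ be the intersection of $G$ with the monodromy group. Choose an orthogonal basis $v_1,\dots,v_b$ of $\Lambda_{\mathbf R}$ with $q(v_i)=1$ for $i\le3$ and $q(v_i)=-1$ for $i>3$, such that $v_1+iv_2$ and $v_3$ are a symplectic class and a Kähler class of a member of $\mathfrak M$. Let $H\simeq SO^0(1,b-3)$ be the subgroup of $G$ fixing $v_1$ and $v_2$.

Call $g\in G$ *generic* if $\langle gv_1,gv_2\rangle^\perp\cap\Lambda=0$. There is then a unique $X_g\in\mathfrak M$ with symplectic class $gv_1+igv_2$, and $gv_3$ is a Kähler class on it. Let $A$ be the finite group of automorphisms of $X_g$ acting trivially on $H^2$, and set
$$\mathcal Y_k:=\Gamma\backslash\{(g,x)\mid g\text{ generic},\ x\in X_g^k/A\}.$$
Haar measure and $\mu^k$ define a probability measure on $\mathcal Y_k$. It is preserved by the action $(g,x)h=(gh,x)$ of $H$, which changes the Kähler class and keeps the pointed complex manifold.

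**Main Theorem.** *Assume that $b\ge5$, and let $k\ge1$. Then:*

1. *$\mathrm{Mod}$ acts ergodically on $\mathrm{Univ}_k$.*
2. *The action of $H$ on $\mathcal Y_k$ is mixing.*
3. *If the period plane of $X\in\mathrm{Teich}$ contains no non-zero rational vector, then $(X,x)$ has dense orbit in $\mathrm{Univ}_k$ for almost all $x\in X^k$.*

No hyperkähler manifold with $b<5$ is known. The proof uses the hyperkähler SYZ theorem. For K3 surfaces and all known deformation types this is an established result (see the references in [AV3]). For arbitrary types we rely on the recent preprints [EM] and [OA], which prove it independently.

The Theorem has a consequence for degenerating Ricci-flat metrics. For generic $g$, put $\omega=gv_3$ and $\eta=g(v_3+v_4)$, so that $\eta$ is nef and isotropic. Let $\nu_{g,\varepsilon}$ be the probability measure on $X_g$ proportional to $|\mathrm{Rm}|^2\,d\mathrm{vol}$ for the Ricci-flat metric in the class $\eta+\varepsilon\omega$.

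**Corollary.** *Assume that $b\ge5$, and let $\psi$ be a continuous function on the total space of a marked Kuranishi family. Then, as $\varepsilon\to0$,*
$$\int_{X_g}\psi\,d\nu_{g,\varepsilon}\longrightarrow\int_{X_g}\psi\,d\mu$$
*locally in measure with respect to $g$.*

Thus, in a typical degeneration of the Kähler class, the curvature spreads uniformly over the manifold. In contrast, when $\eta$ is the fibre class of a general elliptic K3 surface, it concentrates on the singular fibres [GW].

In (3) one cannot in general replace "almost all" by "all", even for $k=1$. For generalized Kummer varieties, the points with non-trivial stabilizer in $A$ form a proper closed invariant set which meets every fibre. Our second result is that K3 surfaces have no exceptional points.

**Proposition.** *Let $X$ be a K3 surface and let $x\in X$ be any point. The orbit of $(X,x)$ is dense in $\mathrm{Univ}_1$ if and only if the period plane of $X$ contains no non-zero rational vector.*

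We prove the Theorem and the Corollary in Section 1, and the Proposition in Section 2. The main new point is an estimate for twistor deformations which is uniform over the whole Kähler cone. Together with Mautner's argument, it shows that a bounded invariant function depends weakly continuously on the complex structure. Such a function can then be evaluated on a dense null set of fibres with large automorphism groups.

Deducing continuity from invariance is a familiar strategy in partially hyperbolic dynamics [ASV]. The flow on $\Gamma\backslash G$ was used to study currents on hyperkähler manifolds in [SSV].

## 1. Proof of the main Theorem

We use the following known results.

**(F1)** The period map of $\mathfrak M$ is a surjective local isomorphism. Over a period with trivial Néron–Severi lattice there is only one point, and its Kähler cone is the positive cone. The monodromy group has finite index in $O(\Lambda)$, so $\Gamma$ is a lattice in $G$. A monodromy operator which preserves the Hodge structure and the Kähler cone comes from an automorphism. ([Hu], [Ve1], [Ma], [BL].)

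**(F2)** The group $A$ acts fibrewise on a small Kuranishi family, and it is the corresponding group of every fibre [HT, Theorem 2.1].

**(F3)** If $b\ge5$, there is an integer $N>0$, depending only on the deformation type, with the following property. If $\mathrm{NS}(X)$ contains no vector with $-N\le q<0$, then the Kähler cone of $X$ is its positive cone. ([AV2, Corollary 1.4]; see [AV3, §2].)

**(F4)** If $e\in\mathrm{NS}(X)$ is non-zero, nef and isotropic, then a multiple of $e$ is the pull-back of an ample class by a Lagrangian fibration $\pi:X\to B$. ([EM, Theorem 1.2], [OA].)

**(F5)** Let $X$ be projective, and let an automorphism fix such a class $e$ and act on $H^2$ as a non-trivial unipotent map. Then a power of it acts on the smooth fibres of $\pi$ by translations. Write the translation vector locally in a flat basis of the first homology of the fibres. This gives a real analytic map to $\mathbf R^{2n}/\mathbf Z^{2n}$ of generic rank $2n$. ([AV3], [AC, Theorem A]. The triviality of a power on $B$ is due to Lo Bianco.)

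*Proof of Theorem (1) and (2).* It suffices to show that every $H$-invariant $f\in L^\infty(\mathcal Y_k)$ is constant. Indeed, an invariant measurable subset of $\mathrm{Univ}_k$ defines such a function, which gives (1). Since $H$ is a non-compact simple Lie group with trivial centre, (2) then follows from the Howe–Moore theorem [Zi, §2.2].

Let $SO(3)\subset G$ be the rotation group of $\langle v_1,v_2,v_3\rangle$. For generic $g$, Yau's theorem gives a hyperkähler triple $(\omega_1,\omega_2,\omega_3)$ on $X_g$ with classes $gv_1,gv_2,gv_3$. If $r\in SO(3)$ and $gr$ is generic, then $X_{gr}$ is the same Riemannian manifold with the rotated triple. The group $A$ preserves the triple. We may therefore define $(g,x)r:=(gr,x)$.

This map preserves the measure on $\mathcal Y_k$, because $\mu$ is the normalized Riemannian volume. It is continuous in $(g,x,r)$ wherever it is defined, because the Ricci-flat metric depends smoothly on the complex structure and the Kähler class. Approximating $f$ in $L^1$ by bounded continuous functions, we obtain
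$$\|f(\,\cdot\,r)-f\|_{L^1(\mathcal Y_k)}\to0\qquad(r\to1).\tag{1.1}$$

The rotations $c_\phi$ of $\langle v_1,v_2\rangle$ commute with $H$, and they only multiply $\sigma$ by a scalar. Treating the Fourier coefficients of $f$ separately, we may assume that $f(\,\cdot\,c_\phi)=e^{ij\phi}f$ for an integer $j$.

Let $\mathcal X\to U\subset\mathfrak M$ be a small Kuranishi family. Let $\hat U\subset G/H$ be the set of orthonormal pairs $p=(\operatorname{Re}[\sigma],\operatorname{Im}[\sigma])$ of its fibres. This is a circle bundle over $U$. Choose a smooth trivialization $\mathcal X\simeq M\times U$ and a Riemannian metric on $M$. We then have smooth families of symplectic forms $\sigma_p$ and measures $\mu_p$ on $M$, and we choose a smooth family of Kähler forms $\kappa_p$. After shrinking $U$, all these data extend beyond its closure. By $H$-invariance, $f$ defines $A$-invariant functions $f_p\in L^\infty(X_p^k)$ for almost all $p\in\hat U$.

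**Claim 1.** *There is a constant $C$ with the following property. Let $p(\theta)$ be a smooth path in $\hat U$, and let $h_\theta$ be a smooth path of diffeomorphisms of $M$. Put $\sigma(\theta)=h_\theta^*\sigma_{p(\theta)}$. Assume that $d\sigma(\theta)/d\theta$ is $1$ or $i$ times a Kähler form for the complex structure defined by $\sigma(\theta)$. Then the vector field $W=\dot h_\theta\circ h_\theta^{-1}$ satisfies*
$$\int_M|W|\,d\mu_{p(\theta)}\le C\,|\dot p(\theta)|.$$

*Proof of Claim 1.* Put $p=p(\theta)$, $\dot\sigma=d\sigma_{p(\theta)}/d\theta$ and $\alpha=\iota_W\sigma_p$. Then $\alpha$ is a $(1,0)$-form on $X_p$, and $|W|\le C|\alpha|$ because $\sigma_p$ is non-degenerate. By Cartan's formula,
$$d\alpha+\dot\sigma=\epsilon\,\omega,\qquad \epsilon\in\{1,i\},$$
where $\omega$ is a Kähler form on $X_p$. We have $|\dot\sigma|\le C|\dot p|$. Since $\omega$ is positive, its mass is controlled by its class:
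$$\|\omega\|_{L^1}\le C\int\omega\wedge\kappa_p^{2n-1}=C\Big|\int\dot\sigma\wedge\kappa_p^{2n-1}\Big|\le C'|\dot p|.$$
Taking $(1,1)$-parts in Cartan's formula, we get $\|\bar\partial\alpha\|_{L^1}\le C|\dot p|$.

It remains to show that $\|\alpha\|_{L^1}\le C\|\bar\partial\alpha\|_{L^1}$. As $H^0(X_p,\Omega^1)=0$, the elliptic operator $\bar\partial^*\bar\partial$ on $(1,0)$-forms is an isomorphism $W^{2,m}\to L^m$ for $m>4n$. Its inverse is bounded uniformly in $p$. Hence every bounded $(1,0)$-form $\varphi$ equals $\bar\partial^*\bar\partial u$ with $\|u\|_{C^1}\le C\|\varphi\|_\infty$. Then
$$|\langle\alpha,\varphi\rangle|=|\langle\bar\partial\alpha,\bar\partial u\rangle|\le C\|\bar\partial\alpha\|_{L^1}\|\varphi\|_\infty,$$
and the estimate follows by duality. ∎

**Claim 2.** *One can define $f_p$ for every $p\in\hat U$, changing it only for a null set of $p$, so that $\|f_p\|_\infty\le\|f\|_\infty$ and the measures $f_p\mu_p^k$ depend weakly continuously on $p$.*

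*Proof of Claim 2.* Let $\psi$ be a smooth $A$-invariant function on the $k$-th fibre power of $\mathcal X$, with bounded $C^1$-norm. For $g\in G$ with $p=gH\in\hat U$, put
$$m(g):=\int_{X_p^k}\psi f_p\,d\mu_p^k.$$
We first show that $m$ agrees almost everywhere with a locally Lipschitz function. Let $g$ range over a small relatively compact open set $V$ over $\hat U$ which injects into $\Gamma\backslash G$.

For vectors $u,v$, let $u\wedge v\in\operatorname{Lie}G$ be the map $z\mapsto(z,v)u-(z,u)v$. Let $w$ be one of $\pm v_4,\dots,\pm v_b$, and put
$$a_s=\exp(s\,w\wedge v_3)\in H,\qquad r_\theta=\exp(\theta\,v_3\wedge v_1)\in SO(3).$$
Then $a_sv_3=\cosh s\cdot v_3+\sinh s\cdot w$. Fix a small real number $t$. For $s\ge0$ put $\theta_s=t/\cosh s$ and $\gamma_s=a_sr_{\theta_s}a_{-s}$. Then
$$\gamma_s=\exp\big(\theta_s\,(a_sv_3)\wedge v_1\big)\longrightarrow\exp(tE)\quad(s\to\infty),\qquad E:=(v_3+w)\wedge v_1.$$
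The map $T_s:y\mapsto((ya_s)r_{\theta_s})a_{-s}$ of $\mathcal Y_k$ covers $g\mapsto g\gamma_s$ and preserves the measures on the fibres. Hence, writing $y=(g,x)$,
$$|m(g\gamma_s)-m(g)|\le\|\psi\|_\infty\!\int|f(T_sy)-f(y)|\,d\mu^k(x)+\|f\|_\infty\!\int|\psi(T_sy)-\psi(y)|\,d\mu^k(x).\tag{1.2}$$
Both $f$ and the measure are $a_s$-invariant, so
$$\|f\circ T_s-f\|_{L^1}=\|f(\,\cdot\,r_{\theta_s})-f\|_{L^1}.$$
By (1.1), the first term on the right of (1.2) therefore tends to $0$ in $L^1(V)$ as $s\to\infty$.

To bound the second term, consider the path $y(\theta)=(ya_s)r_\theta$ for $\theta$ between $0$ and $\theta_s$. It lies over
$$p(\theta)=\big(\cos\theta\cdot gv_1+\sin\theta\cdot ga_sv_3,\ gv_2\big).$$
We have $|\dot p|\le C\cosh s$. So this path has length at most $C|t|$, and it stays in $\hat U$ for small $t$, independently of $s$. For almost all $g$, no non-zero vector of $\Lambda$ is orthogonal to $gv_2$. All periods on the path are then generic. By (F1), the corresponding twistor fibres are fibres of $\mathcal X$.

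By the universal property of $\mathcal X$, locally in $\theta$ these identifications are given by a smooth path of diffeomorphisms $h_\theta$, which carry volume to volume. Let $(\omega_1,\omega_2,\omega_3)$ be the triple of $ga_s$. Then
$$h_\theta^*\sigma_{p(\theta)}=\cos\theta\cdot\omega_1+\sin\theta\cdot\omega_3+i\omega_2 .$$
Its derivative $-\sin\theta\cdot\omega_1+\cos\theta\cdot\omega_3$ is the Kähler form of the rotated triple. Claim 1 therefore gives
$$\int\Big|\frac{d}{d\theta}\psi(y(\theta))\Big|\,d\mu^k(x)\le C\|\psi\|_{C^1}|\dot p(\theta)|.$$
The left side does not depend on the choice of $h_\theta$, as $\psi$ is $A$-invariant. Integrating in $\theta$, we see that the second term of (1.2) is at most $C|t|$, *with $C$ independent of $s$*.

Now let $s\to\infty$. Translations are continuous in $L^1_{\rm loc}(G)$, so
$$|m(g\exp tE)-m(g)|\le C|t|\quad\text{for almost all }g\in V.$$
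Thus the distributional derivative of $m$ along $E$ is bounded. The same argument applies to $(v_3+w)\wedge v_2$, using the case $\epsilon=i$ of Claim 1. The derivatives along $\operatorname{Lie}H$ vanish, and the derivative along $v_1\wedge v_2$ is $\pm ijm$. These directions span $\operatorname{Lie}G$. Hence $m$ has a locally Lipschitz representative, which descends to $\hat U$.

Since $f_p$ is $A$-invariant, averaging over $A$ gives the same conclusion for every $\psi\in C^\infty(M^k)$. Apply it to a countable set of $\psi$ which is dense in $C^0(M^k)$. As $|f_p|\le\|f\|_\infty$, weak compactness shows that $p\mapsto f_p\mu_p^k$ extends from a set of full measure to a weakly continuous family on $\hat U$. The extended family is still dominated by $\|f\|_\infty\mu_p^k$. ∎

We next construct a dense set of fibres with large automorphism groups. We use Oguiso's device [Og, Claim 3] of replacing a class $a$ by $ma+h$, which changes the arithmetic of a lattice while hardly moving its real span. Related lattices appear in [AV1] and [AV3], and related density results in [DORV].

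**Claim 3.** *Let $R\subset\Lambda_{\mathbf R}$ be a subspace of signature $(1,2)$. There are primitive sublattices $S\subset\Lambda$ of rank $3$, with $S_{\mathbf R}$ arbitrarily close to $R$, which contain a non-zero isotropic vector but no vector with $-N\le q<0$.*

*Proof of Claim 3.* The space $R$ lies in a subspace of signature $(3,2)$. After moving $R$ slightly, we may assume that this subspace is $L_{\mathbf R}$ for a primitive sublattice $L\subset\Lambda$. The determinant $D$ of $L$ is positive. By Meyer's theorem $L$ is isotropic, so its rational isotropic lines are dense among the real ones. Moving $R$ again, we may assume that it is spanned by $e,a,a'\in L$, with $e$ primitive and isotropic.

Take a prime $\ell\equiv-1\pmod{8D\cdot N!}$. By quadratic reciprocity, $D$ and $1,\dots,N$ are non-zero squares modulo $\ell$, while $-1$ is not a square. The quadratic space $L/\ell L$ is non-degenerate of dimension $5$, so the class of $e$ lies in a totally isotropic plane $\Pi$. The line $\Pi^\perp/\Pi$ has discriminant $D$. Hence $q$ takes only square values on $\Pi^\perp$.

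Choose $h,h'\in L$ such that $e,h,h'$ reduce to a basis of $\Pi^\perp$. Let $S$ be the saturation of
$$\mathbf Z\langle e,\ m\ell a+h,\ m\ell a'+h'\rangle .$$
Then $S_{\mathbf R}\to R$ as $m\to\infty$. The image of $S$ in $L/\ell L$ has dimension $3$ and contains $\Pi^\perp$, so it equals $\Pi^\perp$. Therefore $S$ represents none of $-1,\dots,-N$. ∎

**Claim 4.** *Let $X\in\mathfrak M$, and assume that $\mathrm{NS}(X)$ is a lattice $S$ of signature $(1,2)$ as in Claim 3. Then the symplectic automorphisms of $X$ which act on $\Lambda$ through $\Gamma$ act ergodically on $X^k$.*

*Proof of Claim 4.* For $k=1$ this is the argument of [Ca] and [AV3]. The manifold $X$ is projective by [Hu], and its Kähler cone is the positive cone by (F3). The isotropic ternary lattice $S$ therefore contains two independent nef isotropic classes $e$ and $e'$. Let $\pi:X\to B$ and $\pi':X\to B'$ be their fibrations (F4).

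Take $d\in S\cap e^\perp$ not proportional to $e$. For a suitable integer $m>0$, the unipotent map $\exp(m\,d\wedge e)$ lies in $\Gamma$. It is the identity on $S^\perp$, so by (F1) it comes from a symplectic automorphism. Pass to a power as in (F5), and let $\tau$ be its translation vector.

For non-zero $(u_1,\dots,u_k)\in(\mathbf Z^{2n})^k$, the locally defined real analytic function $\sum_i\langle u_i,\tau(t_i)\rangle$ of $(t_1,\dots,t_k)\in B^k$ is non-constant by (F5). So it is integral only on a null set. By Kronecker's theorem, the automorphism is ergodic on almost every fibre of $X^k\to B^k$. An invariant function on $X^k$ thus comes from $B^k$, and likewise from $B'^k$.

A positive combination of $e$ and $e'$ is ample. Hence $(\pi,\pi'):X\to B\times B'$ is finite, and it is surjective for dimension reasons. Our two functions on $B^k$ and $B'^k$ therefore agree almost everywhere on $B^k\times B'^k$. By Fubini's theorem they are constant. ∎

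We return to $f$. Given $p\in\hat U$, apply Claim 3 to a subspace $R\subset p^\perp$. Such an $R$ exists as $b\ge5$. Then $S_{\mathbf R}^\perp$ contains positive planes close to the plane of $p$, and a very general one has Néron–Severi lattice $S$. (For $b=5$ this plane is $S^\perp_{\mathbf R}$ itself.) So the set $\mathcal D\subset\hat U$ of points to which Claim 4 applies is dense.

Let $p\in\mathcal D$, and let $\gamma$ be an automorphism of $X_p$ as in Claim 4. It extends to the germ of $\mathcal X$ along $X_p$. The extension covers the linear action of $\gamma$ on $G/H$, which fixes $p$. By the definition of $\mathcal Y_k$,
$$\gamma_*(f_{p'}\mu_{p'}^k)=f_{\gamma p'}\,\mu_{\gamma p'}^k$$
for almost all $p'$ near $p$. By Claim 2 this also holds at $p'=p$. So $f_p$ is constant by Claim 4.

Since $\mathcal D$ is dense, Claim 2 now shows that $f_p$ is constant for every $p$. Thus $f$ comes from an $H$-invariant function on $\Gamma\backslash G$. It is constant by Moore's theorem [Zi, §2.2]. This proves (1) and (2). ∎

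*Proof of Theorem (3).* Let $O\subset\mathrm{Univ}_k$ be a non-empty open set, and put $O^*=\mathrm{Mod}\cdot O$. By (1), $O^*$ has full measure. So it has full measure in some fibre $X_0^k$. As $O^*$ is open, for each $\delta>0$ it has measure greater than $1-\delta$ in all fibres close to this one. The orbit of $X$ is dense in $\mathrm{Teich}$ by [Ve3], so one of these fibres is a translate of $X^k$. Hence $O^*$ has full measure in $X^k$. It remains to let $O$ run through a countable base. ∎

*Proof of Corollary.* Take $w=v_4$ in the definition of $a_s$. The class $ga_sv_3$ is proportional to $\eta+\varepsilon\omega$ with $\varepsilon=e^{-s}/\sinh s$.

For the Ricci-flat metric in a class $\omega$, the integral of $|\mathrm{Rm}|^2$ is a fixed multiple of $c_2\cdot\omega^{2n-2}$. By [Fu], this is a positive constant when $q(\omega)=1$. So a constant multiple of $|\mathrm{Rm}|^2$ defines $\rho\in L^1(\mathcal Y_1)$ with integral $1$ on every fibre, and $\nu_{g,\varepsilon}$ has density $\rho((g,x)a_s)$ with respect to $\mu$.

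We may assume that $\psi$ is real and $A$-invariant. Take $V$ as in Claim 2. Let $u$ be the function on $\mathcal Y_1$ equal to $\psi-\int\psi\,d\mu$ over $V$ and to $0$ elsewhere. For real $v\in L^1(\mathcal Y_1)$, put
$$I_sv(g):=\int u(g,x)\,v((g,x)a_s)\,d\mu(x).$$
If $v$ is bounded, Theorem (2) for $k=2$ gives
$$\|I_sv\|_{L^2}^2=\int_{\mathcal Y_2}(u\otimes u)(y)\,(v\otimes v)(ya_s)\,dy\longrightarrow\int_{\mathcal Y_2}u\otimes u\int_{\mathcal Y_2}v\otimes v=0 .$$
Since $\|I_sv\|_{L^1}\le\|u\|_\infty\|v\|_{L^1}$, approximation gives $I_s\rho\to0$ in $L^1$. This proves the assertion. ∎

## 2. Proof of Proposition

The condition is necessary, because it is necessary for density in $\mathrm{Teich}$. Assume that it holds, and let $\mathcal C\subset\mathrm{Univ}_1$ be the closure of the orbit of $(X,x)$. Kuranishi families are proper, so the image of $\mathcal C$ in $\mathrm{Teich}$ is closed. It contains a dense orbit, so it is all of $\mathrm{Teich}$.

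Thus $\mathcal C$ cuts out a non-empty closed subset $\mathcal C_Y$ of every K3 surface $Y$. It suffices to find one $Y$ with dense orbit in $\mathrm{Teich}$ such that $\mathcal C_Y=Y$.

Let $\pi:Y\to\mathbf P^1$ be an elliptic fibration. Call a smooth fibre $F$ *good* if there is no non-zero $\sigma'\in H^0(Y,K_Y(F))$ such that the class of $\operatorname{Re}\sigma'$ in $H^2(Y\setminus F,\mathbf R)$ is rational.

**Claim 5.** *Assume that all fibres of $\pi$ are integral. If a good fibre $F$ meets $\mathcal C_Y$, then $F\subset\mathcal C_Y$.*

*Proof of Claim 5.* Choose a coordinate $w$ on $\mathbf P^1$ such that $F$ lies over $\infty$, and put $z=1/w$. Let $B^0\subset\mathbf C$ be the set of regular values of $\pi$, and put $Y^0=\pi^{-1}(B^0)$.

For a smooth $(1,0)$-form $\xi$ on an open subset of $\mathbf P^1$, let $\Phi_\xi$ be the time-one flow of the real vector field $W$ with $\iota_W\sigma=\pi^*\xi$. This flow preserves the fibres, and by Cartan's formula
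$$\Phi_\xi^*\sigma=\sigma+\pi^*d\xi.\tag{2.1}$$
In this way the cotangent line at a regular value acts transitively on its fibre by translations. The stabilizers form a bundle of lattices $\mathcal L$, identified with the first homology of the fibres. Local sections of $\mathcal L$ are closed by (2.1).

Let $\mathcal T$ be the group of smooth compactly supported sections of $T^*B^0/\mathcal L$. Each $\tau\in\mathcal T$ defines a $2$-form $d\tau$, and a diffeomorphism $\Phi_\tau$ of $Y$ which satisfies (2.1) and is the identity near $F$. Put
$$t(\tau)=\int d\tau,\qquad t'(\tau)=\int w\,d\tau,\qquad \Sigma=\{(t(\tau),t'(\tau))\mid\tau\in\mathcal T\}.$$
Then $\Sigma$ is a subgroup of $\mathbf C^2$. We show that it is dense.

The surface $B^0$ retracts onto a finite embedded graph. So a class $T\in H_2(Y^0,\mathbf Z)$ is represented by tubes over the edges $c_j$, together with chains in the fibres over the vertices. The tubes are swept out by sections $u_j$ of $\mathcal L$ whose signed sum vanishes at each vertex. For a holomorphic function $\varphi$ on $B^0$, we have
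$$\int_T\varphi\,\sigma=\pm\sum_j\int_{c_j}\varphi\,u_j .$$

Take a locally finite cover of $B^0$ by small discs $D_i$, with a partition of unity $\rho_i$. The condition at the vertices allows us to choose on $D_i$ a section $k_i$ of $\mathcal L$ which is locally constant off the graph and jumps by $u_j$ across $c_j$. We take $k_i=0$ if $D_i$ misses the graph. Put $\zeta=-\sum\rho_ik_i$. On $D_l$, the form $\zeta+k_l=\sum\rho_i(k_l-k_i)$ is smooth. So $\zeta$ modulo $\mathcal L$ is an element $\tau\in\mathcal T$. Stokes' theorem on the complement of the graph gives
$$\int\varphi\,d\tau=\pm\sum_j\int_{c_j}\varphi\,u_j ,$$
with a sign independent of $\varphi$. Hence $(\int_T\sigma,\int_Tw\sigma)\in\Sigma$.

Suppose that $\Sigma$ is not dense. Then there is $(\lambda,\lambda')\ne(0,0)$ such that $\operatorname{Re}(\lambda t+\lambda't')\in\mathbf Z$ on $\Sigma$. So the real part of $\sigma'=(\lambda+\lambda'w)\sigma$ has integral periods on $Y^0$. The kernel of $H^2(Y\setminus F,\mathbf R)\to H^2(Y^0,\mathbf R)$ is spanned by the classes of the components of the singular fibres. These classes are zero, since the fibres are integral and homologous to $F$. Thus $\operatorname{Re}\sigma'$ is rational on $Y\setminus F$, which contradicts the goodness of $F$. So $\Sigma$ is dense.

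Fix a compactly supported $2$-form $\beta$ on $\mathbf C$ with $\int\beta=1$ and $\int w\beta=0$. For $t\in\mathbf C$, the form $\sigma_t=\sigma+t\pi^*\beta$ is closed, and it satisfies $\sigma_t^2=0$ and $\sigma_t\bar\sigma_t=\sigma\bar\sigma$. It therefore defines a K3 surface $Y_t$ on the same smooth manifold. This is the degenerate twistor deformation of [Ve5].

Let $\tau\in\mathcal T$, and put $t=t(\tau)$ and $t'=t'(\tau)$. The form $t\beta-d\tau$ has integral zero. So it equals $d\xi=\bar\partial\xi$ for a smooth $(1,0)$-form $\xi$ on $\mathbf P^1$, which is holomorphic near $\infty$. Write $\xi(\infty)=c\,dz$. By Stokes' theorem,
$$-t'=\int w\,d\xi=-2\pi i\,c .$$
By (2.1), $\Phi_\tau\circ\Phi_\xi$ is a biholomorphism $Y_t\to Y$. On $F$ it is the translation by $(t'/2\pi i)\,dz$. Hence, for $y\in F\cap\mathcal C_Y$,
$$\Big(Y_t,\ y-\frac{t'}{2\pi i}\,dz\Big)\in\mathcal C\qquad\text{for all }(t,t')\in\Sigma .$$
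Since $\Sigma$ is dense, we may let $t$ tend to $0$ and $t'$ to any complex number. As $\mathcal C$ is closed, $F\subset\mathcal C_Y$. ∎

**Claim 6.** *There is a smooth surface $Y\subset(\mathbf P^1)^3$ of degree $(2,2,2)$ such that:*

*(a) all fibres of the three elliptic fibrations $\pi_i:Y\to\mathbf P^1$ are integral;*

*(b) every point of $Y$ lies on a smooth fibre of some $\pi_i$;*

*(c) the period plane of $Y$ contains no non-zero rational vector;*

*(d) all smooth fibres of all $\pi_i$ are good.*

*Proof of Claim 6.* The non-integral curves of degree $(2,2)$ have codimension $2$ in their linear system. So (a) holds for a general surface.

For (b), work among the smooth surfaces satisfying (a). By homogeneity, it suffices to show that those for which the origin lies on three singular fibres have codimension at least $4$. Passing through the origin is one condition. Fix the coefficients of the pure powers of the coordinates $x_1,x_2,x_3$. The fibre $x_1=0$ has equation $Q+x_2x_3B_1$, where $Q$ is fixed and $B_1$ is an arbitrary form of degree $(1,1)$. The three forms $B_1,B_2,B_3$ obtained in this way are independent.

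By (a), $Q$ vanishes on neither axis, so the system $Q+x_2x_3B_1$ has finitely many base points. Its general member is smooth away from the origin, by Bertini's theorem and by differentiating at the base points. It is smooth at the origin unless the coefficients of $x_2$ and $x_3$ both vanish. So if at most one of the three linear coefficients is zero, the three singular fibres impose three further conditions. If two are zero, this is two conditions. The third is then non-zero by smoothness, and two of the fibres impose two more conditions. This proves (b) for a general surface.

Take a surface with (a) and (b), and let $e_1,e_2,e_3$ be its fibre classes. Its small deformations on which these classes remain algebraic form a manifold $\mathcal W$ of complex dimension $17$. They are again surfaces of degree $(2,2,2)$ with (a) and (b). We show that (c) and (d) hold almost everywhere on $\mathcal W$. For (c), the period planes containing a given non-zero vector form a set of real dimension at most $17$.

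Assume (c), and let $\sigma'$ violate the goodness of a fibre $F$. If $\sigma'$ were holomorphic, then $\operatorname{Re}[\sigma']$ would lie in $H^2(Y,\mathbf Q)+\mathbf R[F]$. Projecting to $\langle e_1,e_2,e_3\rangle^\perp$, we would find that $\operatorname{Re}[\sigma']$ is rational, against (c). So $\sigma'$ has a pole along $F$ and vanishes along another fibre $F'$.

Let $\mathcal Z$ be the complex manifold of all triples $(Y,F,\sigma')$, where $Y\in\mathcal W$, $F$ is a smooth fibre of $\pi_i$, and $\sigma'\in H^0(K_Y(F))$ has a pole. It has dimension $17+1+2=20$. Locally on $\mathcal Z$, the class of $\sigma'$ defines a holomorphic map $P$ to the fixed space $H^2(Y\setminus F,\mathbf C)$. By the logarithmic form of Griffiths' formula, the component of $dP$ in $H^1(\Omega^1_Y(\log F))$ is the composite
$$T\mathcal Z\longrightarrow H^1(T_Y(-\log F))\xrightarrow{\ \lrcorner\,\sigma'\ }H^1(\Omega^1_Y(\log F)),$$
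where the first arrow is the Kodaira–Spencer map of the pair $(Y,F)$.

The first arrow kills only the two directions in which $\sigma'$ alone varies. This follows from $H^0(T_Y)=0$ and the sequence $0\to T_Y(-\log F)\to T_Y\to N_F\to0$.

The second arrow comes from an injection of sheaves with cokernel $\Omega^1_Y|_{F'}$. This cokernel is an extension of $\Omega^1_{F'}$ by $\mathcal O_{F'}$. The curve $F'$ is smooth, nodal or cuspidal, so the map $\Omega^1_{F'}\to\omega_{F'}\simeq\mathcal O_{F'}$ has a kernel of length at most $2$. Hence $h^0(\Omega^1_Y|_{F'})\le4$, and the second arrow has a kernel of dimension at most $4$.

So $dP$ has complex rank at least $14$ everywhere, and $\operatorname{Re}P$ has real rank at least $14$. Each level set of $\operatorname{Re}P$ therefore lies locally in a real submanifold of dimension $26$. Its image in $\mathcal W$, which has real dimension $34$, is a null set. There are only countably many rational classes, so (d) holds almost everywhere. ∎

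Take $Y$ as in Claim 6. By (b), a point of $\mathcal C_Y$ lies on a smooth fibre $F$ of some $\pi_i$. By Claim 5, $F\subset\mathcal C_Y$. For $j\ne i$, every fibre of $\pi_j$ meets $F$, because $e_i\cdot e_j=2$. By Claim 5 again, all smooth fibres of $\pi_j$ lie in $\mathcal C_Y$, and so $\mathcal C_Y=Y$. By (c) and [Ve3], the orbit of $Y$ is dense in $\mathrm{Teich}$. Hence $\mathcal C=\mathrm{Univ}_1$, which proves the Proposition. ∎
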